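\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem*{maintheoremA}{Theorem A}
\newtheorem*{maintheoremB}{Theorem B}
\newtheorem*{maintheoremC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\Sr}{\mathcal S}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathsf L}
\newcommand{\cc}{\mathsf c}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fe}{\mathfrak e}
\newcommand{\Ai}{A_{\rm in}}
\newcommand{\Ao}{A_{\rm out}}
\newcommand{\jb}[1]{\langle #1\rangle}
\let\e=\varepsilon

\begin{document}
\title[Rough hard-sphere Boltzmann dynamics]{Rough Hard-Sphere Boltzmann Dynamics:\\
Realization of Supersolutions and Finite-Time Loss of Energy}
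\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the energy inequality of the DiPerna--Lions theory can be strict for
the hard-sphere Boltzmann equation on the three-dimensional torus. For every $\e>0$
there is a renormalized solution with finite mass, energy and entropy, satisfying the
entropy inequality, whose kinetic energy is constant up to a finite time and is at
most $\e$ times its initial value afterwards.

The proof rests on a flexibility theorem. A sufficiently regular positive source in
the hard-sphere equation can be traded for a finite-entropy perturbation of the
datum, and the solution moves by at most three times the mass and energy of the
source. No stability of the forced solution is required. We apply this to an infinite
chain of concentric shells that hand their energy to one another almost without loss.
\end{abstract}

\maketitle
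\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A collision of two hard spheres preserves their kinetic energy. Whether the gas as a
whole does so is a different matter once its distribution is rough. For large data,
the general existence theorem for the Boltzmann equation is that of DiPerna and Lions
\cite{DL89,DL91}, and it gives only an energy inequality. The a priori bounds do not
prevent a vanishing mass from carrying a fixed energy to infinite speed. The same
possibility produces the defect measure in the momentum balance \cite{LM}, and it is
one reason why hydrodynamic limits of renormalized solutions must be proved without
the local conservation laws \cite{Golse,Villani}.

No loss has been exhibited so far. Spatially homogeneous hard-sphere solutions cannot
lose energy \cite{Lu,MW}, although they can gain it \cite{Wennberg}. In one space
dimension, Cercignani proved conservation for truncated kernels \cite{Cercignani},
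and Zhu obtained pointwise bounds for hard spheres \cite{Zhu}. Renormalized
hard-sphere solutions are now known to be nonunique \cite{O1}, even among those that
satisfy every local conservation law \cite{O2}. Singularities have been built from
Euler implosions for very hard potentials, for the Landau equation \cite{BCGJVY} and
for the Boltzmann equation \cite{JSWZZ}; see \cite{GHS} for obstructions. Those
constructions do not reach hard spheres, and the energy in their collapsing core
tends to zero.

Our starting point is the work of Bae, Chen and Kim \cite{BCK}. They show that no
energy escapes in the axisymmetric incompressible Euler limit when the relative
vorticity lies in $L^1\cap L^{4/3}$. They then ask whether a fluid mechanism of
escape could be lifted to a renormalized Boltzmann solution with a strict energy
inequality. This leads to the following question.
\begin{quote}\itshape
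Can a renormalized solution of the hard-sphere Boltzmann equation, with finite entropy
and subject to the $H$-theorem, lose kinetic energy?
\end{quote}
We show that it can lose almost all of it. The fluid mechanism that we lift is
compressible and spherically symmetric. The lifting uses no stability theory.

\subsection{Loss of energy}
On $\mathbb T^3\times\R^3$, with $\T=\partial_t+v\cdot\nabla_x$, we consider
\begin{equation}\label{eq:B}
 \T f=Q(f,f):=Q^+(f,f)-f\,\nu[f],\qquad \nu[f](v)=\int|v-v_*|f(v_*)\,dv_*,
\end{equation}
where
\[
 Q^+(f,g)(v)=\frac1{4\pi}\iint_{\R^3\times\mathbb S^2}|v-v_*|f(v')g(v_*')\,dn\,dv_*,
 \qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2n .
\]
Put $\mathcal E(f)=\iint f|v|^2$ and $\mathcal H(f)=\iint f\log f$. Let
$\mathcal D(f)\ge0$ be the entropy dissipation, and let
$L^1_2=L^1(\jb v^2dx\,dv)$.

\begin{definition}
A \emph{DiPerna--Lions solution} is a nonnegative $f\in C([0,\infty);L^1)$ with
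$\sup_t\iint f(\jb v^2+|\log f|)<\infty$ and the following properties. Both
$Q^+(f,f)/(1+f)$ and $f\nu[f]/(1+f)$ are locally integrable, and
$\T\log(1+f)=Q(f,f)/(1+f)$ in distributions. Mass is conserved locally and momentum
globally. Finally,
\[
 \mathcal E(f(t))\le\mathcal E(f(0)),\qquad
 \mathcal H(f(t))+\int_0^t\mathcal D(f)\le\mathcal H(f(0)).
\]
\end{definition}
Such a solution exists for every nonnegative datum with finite mass, energy and
entropy \cite{DL89,DL91,CIP}.

\begin{maintheoremA}[Strict energy inequality for hard spheres]
For every $\e>0$ there are $T_*>0$ and a nonzero DiPerna--Lions solution $f$ of
\eqref{eq:B} such that
\[
 \mathcal E(f(t))=\mathcal E(f(0))\quad(0\le t<T_*),\qquad
 \mathcal E(f(t))\le\e\,\mathcal E(f(0))\quad(t\ge T_*).
\]
\end{maintheoremA}

The datum is rough. Before $T_*$, the solution is a strong limit of locally Lipschitz
solutions with vanishing sources, the kinetic analogue of the approximations used in
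\cite{BCK}. We do not assert that it is a limit of the particular truncation of
\cite{DL89}, or that every solution with the same datum loses energy. The whole space
and non-cutoff kernels are not treated here.

\subsection{Realization of supersolutions}
Write $\Sr[F]=\T F-Q(F,F)$ for the \emph{source} of $F$, and
$\|S\|=\iiint S\jb v^2\,dt\,dx\,dv$. Set
\[
 \phi(v)=\jb v^{-20},\qquad \Phi(v)=\jb v^{-19}.
\]
We call a locally Lipschitz $F$, with locally Lipschitz source $S$,
\emph{$\Lambda$-tame} at $(t,x)$ if
\begin{equation}\label{eq:tame}
 \Lambda^{-1}\phi\le F\le\Lambda\phi,\quad \Lambda^{-1}\Phi\le S\le\Lambda\Phi,\quad
 |\nabla_{t,x,v}F|\le\Lambda\jb v^2\phi,\quad |\nabla_{t,x,v}S|\le\Lambda\jb v^2\Phi .
\end{equation}
For $0<T_*\le1$ let $d(t,x)=((T_*-t)^2+|x|^2)^{1/2}$. In this formula the distance
$|x|$ to the origin of $\mathbb T^3$ is smoothed, with values in $[\frac13,\frac12]$,
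where it exceeds $\frac13$.

\begin{definition}
A function $F^0$ on $[0,T_*)\times\mathbb T^3\times\R^3$, with source $S^0$, is a
\emph{regular supersolution} if it is $2^{\mathsf A}$-tame everywhere for some
$\mathsf A\ge1$. It is a \emph{singular supersolution} if, for some $\mathsf A\ge1$,
it is $(2/d)^{\mathsf A}$-tame everywhere, $\|S^0\|<\infty$, and
\begin{equation}\label{eq:sing}
 \nu[F^0]\ge \mathsf A^{-1}d^{-2}\jb v,\qquad
 \iiint_{d\le h}S^0\le\mathsf A|\log h|^{-2}\quad(0<h<\tfrac12).
\end{equation}
\end{definition}

\begin{maintheoremB}[Realization of supersolutions]
For every regular or singular supersolution $F^0$ there is a DiPerna--Lions solution
$f$ of the unforced equation \eqref{eq:B} such that
\[
 \sup_{0\le t<T_*}\|f(t)-F^0(t)\|_{L^1_2}\le3\|S^0\|.
\]
On $[0,T_*)$, $f$ is the uniform limit in $L^1_2$ of positive locally Lipschitz
functions $F_m$ with $\Sr[F_m]\ge0$ and $\|\Sr[F_m]\|\to0$. In particular, it
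conserves energy on $[0,T_*)$.
\end{maintheoremB}

The constant $3$ does not depend on $F^0$. The forced flow may be highly unstable,
and it may have infinitely many stages.

\begin{maintheoremC}[A supersolution that concentrates its energy]
For every $\e>0$ there are a singular supersolution $F^0$ and $E>0$ such that
$\|S^0\|\le\e E$, $|\mathcal E(F^0(t))-E|\le\e E$ for $t<T_*$, and
\[
 \limsup_{t\uparrow T_*}\iint_{|x|>h}F^0(t)|v|^2\le\e E\qquad\text{for every }h>0.
\]
\end{maintheoremC}

\subsection{Mechanisms: a spherical cradle and shielded pellets}

\medskip
\paragraph{\textbf{The cradle.}}
An elastic collision of a mass $m_j$ with a resting mass $m_{j+1}$ transfers all of
the energy except a fraction of order $(1-m_{j+1}/m_j)^2$. For $m_j=j^{-3}$ these
losses are summable. We use thin cold shells of dyadic radii, separated by light gas.
The local Knudsen number then tends to zero, so a Chapman--Enskog correction turns the
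flow into a supersolution. Cumulation of energy in layered media is an old idea in gas
dynamics \cite{Zababakhin}.

\medskip
\paragraph{\textbf{The pellets.}}
To remove the source, we store its mass in the datum as many small pellets. Each is a
very cold and dense Maxwellian cloud, of the affine type found in \cite{Dyson,BGGL}.
It travels along a line and is heated, and so released, at a prescribed time. Until
then an outward wind shields it from the surrounding gas. The wind is opaque to that
gas but almost free of collisions with itself. It resembles the vapor that shields a
fuel pellet in a plasma \cite{PT}. Wind and heating need a new source, which is much
smaller than the old one. We then repeat the step, as in convex integration
\cite{DLS}. All scales in one step are powers of a single parameter, so the entropy
cost per unit mass is logarithmic, and the total cost is finite.

\medskip
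\paragraph{\textbf{Plane averages.}}
We never solve a nonlinear kinetic equation before $T_*$. We only compare a
prescribed production with the gain term, in the spirit of \cite{KS}. The released
matter is large on thin sets of velocities, but its integrals over planes are close
to those of a smooth function. By Carleman's formula \cite{Carleman,Arkeryd}, these
integrals control the collision operator.

\subsection{Proof architecture and organization}
Section~\ref{sec:planes} contains the collision estimates and the lifting lemma.
Section~\ref{sec:cradle} proves Theorem~C. Section~\ref{sec:pellet} constructs one
pellet, and Section~\ref{sec:step} uses many of them to reduce the source.
Section~\ref{sec:limit} proves Theorems~B and~A. Throughout, $\zeta$ is a smooth
nondecreasing function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and
$\bar\zeta=1-\zeta$.

\section{Plane averages and the lifting of fluid supersolutions}\label{sec:planes}
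\subsection{The plane order}
For functions of $v$, write $g\preceq h$ if $\int_{\mathsf P}g\le\int_{\mathsf P}h$
for every affine plane $\mathsf P$. Set
\[
 N(g)=\inf\{C:-C\phi\preceq g\preceq C\phi\},\qquad
 I(g)=\sup_v\int\frac{|g(w)|\jb w^{20}}{|v-w|}\,dw .
\]

\begin{lemma}[Collision bounds]\label{lem:coll}
Let $f,g,h\ge0$.
\begin{enumerate}
\item[(i)] If $g\preceq h$, then $Q^+(f,g)\le Q^+(f,h)$. The same monotonicity holds
for $\nu[g]$, $\int g$, $\int g\jb v^2$ and $g*|v|^{-1}$.
\item[(ii)] One has
\[
 Q^+(f,\phi)(v)\le\tfrac18\nu[f](v)\phi(v)
 +C\phi(v)\int_{\jb w\ge|v|/100}\frac{f(w)\jb w^{20}}{|v-w|}\,dw .
\]
This remains true if the exponent $20$, here and in $\phi$, is replaced by $100$.
\item[(iii)] $Q^+(f,g)=Q^+(g,f)\le CN(g)\min\{N(f),I(f)\}\Phi$.
\item[(iv)] If $\mathcal O$ is a cone of angle $\alpha$ with vertex $0$, or a ball
of radius $\alpha$, then $N(\phi\mathbf 1_{\mathcal O})\le C\alpha$. Also
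$N(\Phi/|v|)\le C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Carleman's formula reads
\begin{equation}\label{eq:carl}
 Q^+(f,g)(v)=\frac1\pi\int\frac{f(w)}{|v-w|}\Big(\int_{v+(v-w)^\perp}g\Big)dw .
\end{equation}
The kernels $|v-w|$, $1$, $\jb w^2$ and $|v-w|^{-1}$ are averages over unit vectors
$n$ of nonnegative functions or measures of $w\cdot n$. This proves (i).

For $g=\phi$ and $n=(v-w)/|v-w|$, the inner integral in \eqref{eq:carl} is
$\frac\pi9\jb{v\cdot n}^{-18}$. Since $v\wedge n=w\wedge n$, we have
\begin{equation}\label{eq:geo}
 \jb v^2\le\jb{v\cdot n}^2+|w|^2 .
\end{equation}
If $\jb w<|v|/100$, it follows that
$\frac19\jb{v\cdot n}^{-18}|v-w|^{-1}\le\frac18|v-w|\phi(v)$. Otherwise
$1\le C\jb w^{20}\phi(v)$. This proves (ii).

By (i) and (ii), $Q^+(f,g)\le CN(g)I(f)\Phi$. One of $v',v_*'$ has length at least
$|v|/\sqrt2$, so \eqref{eq:carl} gives
$Q^+(\phi,\phi)\le C\jb v^{-18}(\phi*|v|^{-1})\le C\Phi$. This proves (iii). A cone
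of angle $\alpha$ meets a plane, inside $\{|v|\le R\}$, in a set of area
$O(\alpha R^2)$. Dyadic summation gives the first bound in (iv), and the other two
are immediate.
\end{proof}

\subsection{The lifting lemma}
Let $\M$ be the standard Gaussian. Given smooth $\rho,\Theta>0$ and $u$, put
\[
 \xi=\frac{v-u}{\sqrt\Theta},\qquad M=\rho\Theta^{-3/2}\M(\xi),\qquad p=\rho\Theta,
 \qquad D=\partial_t+u\cdot\nabla .
\]
The defects in the compressible Euler system are
\[
 \sigma=D\rho+\rho\operatorname{div}u,\qquad \mathbf f=\rho Du+\nabla p,\qquad
 q=Dp+\tfrac53p\operatorname{div}u .
\]
The moments of $\T M$ against $1$, $v-u$, $|v-u|^2$ are $\sigma$, $\mathbf f$, $3q$.
When $\sigma>0$ we write $\T M=\sigma\Theta^{-3/2}P(\xi)\M(\xi)$, where $P$ is a
cubic polynomial.

\begin{lemma}[Lifting]\label{lem:lift}
There is an absolute constant $C_0$ with the following property. Let $K\ge C_0$ and
$0<\chi\le1$ be $C^2$ functions of $(t,x)$. On an open set, assume:
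\begin{enumerate}
\item[(a)] $\sigma>0$, $q\ge\sigma\Theta/K$, $|\mathbf f|^2\le\sigma q$, and the
coefficients of $P$ are bounded by $K$;
\item[(b)] the following are bounded by $K^{-C_0}\rho\sqrt\Theta$: the quantities
$\sigma/\rho$, $\nabla u$, $\Theta^{-1/2}Du$, and the derivatives $D$ and
$\sqrt\Theta\nabla$ of $\log\rho$, $\log\Theta$, $\log\sigma$, $\log K$, $\log\chi$
and of the coefficients of $P$.
\end{enumerate}
Then there is $\Psi=\sigma\rho^{-1}\Theta^{-2}\psi(\xi;P,K)$ such that
\begin{gather}
 \Sr[M+\chi\Psi]\ge(1-\chi)\T M+\chi K^{-2}\sigma\Theta^{-3/2}\Phi(\xi),\qquad
 \int\Sr[M+\chi\Psi]\,dv\le2\sigma,\label{eq:lift}\\
 |\Psi|\le K^{-1}\rho\Theta^{-3/2}\phi(\xi),\qquad
 M+\Psi\ge K^{-2}\sigma\rho^{-1}\Theta^{-2}\phi(\xi).\label{eq:lift2}
\end{gather}
Moreover, $\Psi\ge0$ for $|\xi|^2\ge C_0\log K$. Up to two derivatives of $\psi$, in
$P$, in $K$ or under $\jb\xi\nabla_\xi$, are bounded by $K^{C_0}\phi(\xi)$.
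\end{lemma}
The proof is given in Appendix~\ref{sec:app}.

\section{The spherical cradle}\label{sec:cradle}
\subsection{An infinite chain of shells}
Fix a large integer $j_0$ and set
\[
 r_j=2^{j_0-j-3},\qquad m_j=j^{-3},\qquad V_j=j^{3/2},\qquad P_j=j^{-10}r_j^{-3}.
\]
Shell $j\ge j_0$ has radius $R_j(t)$. The cushion just inside it has pressure $p_j$
and relative volume $w_j=(R_j^3-R_{j+1}^3)/(r_j^3-r_{j+1}^3)$. Let $\eta$ be smooth
and nondecreasing, with $\eta(x)=x$ for $x\le\frac12$ and $\eta(x)=1$ for
$x\ge\frac32$. We solve
\begin{equation}\label{eq:chain}
 m_j\ddot R_j=R_j^2(p_j-p_{j-1}),\qquad p_j=\Pi_jw_j^{-5/3},\qquad
 \Pi_j=P_j\,\eta(p_{j-1}/P_j).
\end{equation}
At the outer end we set instead $\Pi_{j_0}=\Pi_{j_0-1}=p_{j_0-1}=P_{j_0}$ and
$R_{j_0-1}=r_{j_0-1}$. Initially $R_j=r_j$, $\dot R_{j_0}=-V_{j_0}$, and the other
shells are at rest. The last equation in \eqref{eq:chain} heats the inner cushions
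just enough to hold their shells still until they are needed.

\begin{lemma}[Transfer of energy]\label{lem:chain}
There are times $0=t_{j_0-1}<t_{j_0}<\cdots\uparrow T_*\le1$, with
$t_{j+1}-t_j\asymp r_j/V_j$, and a solution of \eqref{eq:chain} on $[0,T_*)$ such
that:
\begin{enumerate}
\item[(i)] on $[0,t_j]$ the shells $i>j$ are at rest and $p_i=\Pi_i=p_j$;
\item[(ii)] $R_j(t_j)=0.9\,r_j$, $\dot R_j(t_j)=-V_j(1+O(1/j_0))$, and $\Pi_j=P_j$
for $t\ge t_j$;
\item[(iii)] for $t\ge t_{j+1}$, $R_j=r_{j+1}(1+O(1/j))$, $\dot R_j=O(V_j/j)$ and
$p_j\asymp P_j$;
\item[(iv)] always $w_j\gtrsim j^{-15}$ and $\dot R_j\le Cj^{-10}V_j$, and on
$[t_j,t_{j+1}]$ one has $\partial_t\log\Pi_i\ge-Cj^{-10}V_j/r_j$ for every $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction on $j$, and by continuity in time within each step. Take
$r_j,V_j,m_j$ as units. Then $P_j=\beta:=j^{-10}$, and the next mass is
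$m=1-O(1/j)<1$. Until $t_{j_0}$ the first shell moves freely, up to $O(\beta)$.

Suppose that $t_j$ has been reached, and let $t_{j+1}$ be the first time at which
$R_{j+1}=0.45$. Until then $w_{j+1}\ge0.69$, so $p_{j+1}\le2P_{j+1}\le P_{j+2}/2$.
This gives (i), and the system is finite. The pressures $p_{j\pm1}$ are $O(\beta)$.
The gap $g=R_j-R_{j+1}$ satisfies
\begin{gather*}
 \ddot g=(R_j^2+R_{j+1}^2/m)\,p_j+O(\beta),\qquad p_j\asymp\beta g^{-5/3},\\
 \tfrac d{dt}\big(\dot R_j+m\dot R_{j+1}\big)=O(\beta g^{-2/3}),\qquad
 \tfrac d{dt}\big(\dot R_j^2+m\dot R_{j+1}^2+p_j(R_j^3-R_{j+1}^3)\big)=O(\beta).
\end{gather*}
At $t_j$ we have $g=0.4$ and $\dot g=-1+O(1/j_0)$. Integrating $\dot g\ddot g$ shows
that $g$ decreases until some time $t'$ and then increases, with
$g\asymp\beta^{3/2}+|t-t'|$. Hence the momentum changes by $O(\beta)$. Up to
$O(\beta g^{-2/3})$, the two velocities therefore keep their initial values before
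$t'$. After $t'$ they have, to the same accuracy, the elastic values
\[
 \frac{1-m}{1+m}\dot R_j(t_j)\le0,\qquad \frac2{1+m}\dot R_j(t_j).
\]
Thus $t_{j+1}-t_j\asymp1$, and shell $j+1$ receives the fraction $1+O(j^{-2})$ of the
energy. The product of these fractions is $1+O(1/j_0)$. Statement (iii) holds at
$t_{j+1}$. It persists, because both gaps next to shell $j$ then stay of order one,
so that the force is $O(\beta)$ during the remaining time $O(1)$.

The pressure $p_j$ increases until $w_j=\frac15$, and then $p_j\ge\frac32P_{j+1}$.
Afterwards $w_j\le\frac15$ forever, since $R_j\le0.51$ after $t'$. So $\Pi_{j+1}$ is
nondecreasing on $[t_j,t_{j+1}]$ and saturates at $P_{j+1}$. On this interval
$\ddot R_j\ge-C\beta$ and $\ddot R_{j+1}\le C\beta$. The final value of $\dot R_j$
and the initial value of $\dot R_{j+1}$ then bound both velocities above by $C\beta$.
Since $\Pi_i=\Pi_{j+1}w_{j+1}^{-5/3}$ for $i\ge j+2$, statement (iv) follows.
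\end{proof}

\subsection{From the chain to a supersolution}
\begin{proof}[Proof of Theorem~C]
\emph{Step 1: a smooth flow.}
Label a particle of initial radius $r$ by $y=r^3/3$. Put $y_j=r_j^3/3$ and
$h_j=j^{-C_1}r_j^3$, where $C_1$ is large and is fixed before $j_0$. Let $\Xi_j(y)$
rise smoothly from $0$ to $1$ on the layer $|y-y_j|\le h_j$. On this layer set
$p=p_j+(p_{j-1}-p_j)\Xi_j$, and extend $p$ as a constant in $y$ between and outside
the layers. Define $\Pi(t,y)$ from the $\Pi_j$ in the same way. The radius $X(t,y)$
of a particle is given by
\[
 \frac{X^3}3=\int_0^yJ,\qquad J=(\Pi/p)^{3/5}+\sum_{j\ge j_0-1}e_j(t)\psi_j(y).
\]
Here $\psi_j\ge0$ is a bump of integral one at scale $r_j^3$, in the middle of
$(y_{j+1},y_j)$. The $e_j$ are chosen so that $X(t,y_j)=R_j$. This defines a radial
velocity $u$, which vanishes near the origin and for $|x|\ge\frac14$.

Let $\ell=j_0+\log(2/d)$, and define $\rho=\rho_s+\rho_g$ by
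\[
 \rho_sJ=\sum_jm_j\zeta_j(t)\Xi_j'(y),\qquad \rho_g=p^{3/5}d^{-6/5}\ell^{-C_1}.
\]
The factor $\zeta_j$ rises from $0$ to $1$ on $[t_{j-3},t_{j-2}]$, while shell $j$ is
at rest. It equals $1$ for $j\le j_0+2$.

In this step the exponents $C$ do not depend on $C_1$. Differentiating
\eqref{eq:chain} gives $|\partial_t^nR_j|\le j^Cr_j^{1-n}$ for each fixed $n$. For
$j\ge j_0$, the function $e_j$ and its time derivatives at scale $r_j$ are
$O(j^Ch_j)$. The same holds for $e_{j_0-1}-y_{j_0}+R_{j_0}^3/3$. Now
$q/p=\partial_t\log(pJ^{5/3})$ and $\sigma J=\partial_t(\rho J)$ at fixed $y$. By
Lemma~\ref{lem:chain}(iv), the outward speed is at most $\ell^{-8}$, and we obtain
\begin{equation}\label{eq:weak1}
 q\ge-\ell^{-7}p/d,\qquad \sigma\ge-\ell^{-7}\rho/d .
\end{equation}
On layer $j$, the radial component of $\rho_sDu+\nabla p$ is
\[
 J^{-1}\Xi_j'\big[m_j\zeta_j\ddot X+X^2(p_{j-1}-p_j)\big]=\rho_s\,O(j^{C-C_1}/r_j),
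\]
by \eqref{eq:chain}. Elsewhere $\rho_s$ and $\nabla p$ vanish. Since
$\rho_s/p\le\ell^{C+C_1}$, $\rho_g/p\le\ell^{C-C_1}$ and $|Du|\le\ell^C/d$, a large
$C_1$ gives
\begin{equation}\label{eq:weak2}
 |\mathbf f|\le\ell^{-7}\sqrt{\rho p}/d .
\end{equation}

\emph{Step 2: strict inequalities.}
From now on $C$ may depend on $C_1$. By construction, $d^3\rho$ and $d^3p$ lie
between $\ell^{-C}$ and $\ell^C$, and $|u|\le\ell^C$. The derivatives of order
$n\le3$ of $\log\rho$, $\log p$ and $u$ are bounded by $\ell^Cd^{-n}$. Multiply both
$\rho$ and $p$ by $Ze^\Omega$, where $Z$ is a large constant and
\[
 \Omega=\frac1{j_0+\log(2/\tau)},\qquad \tau=T_*-t+e^{-j_0}|x|^2 ,
\]
with $|x|$ smoothed as in $d$. We have
$\partial_t\Omega=\Omega^2/\tau\gtrsim\ell^{-2}/d$ and
$|\nabla\Omega|\lesssim e^{-\ell}\partial_t\Omega$. By
\eqref{eq:weak1}--\eqref{eq:weak2}, the new fields satisfy
\[
 \sigma\ge\tfrac12\rho\,\partial_t\Omega,\qquad q\ge\tfrac12p\,\partial_t\Omega,\qquad
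 |\mathbf f|\le\tfrac12\sqrt{\rho p}\,\partial_t\Omega .
\]
Hypothesis (a) of Lemma~\ref{lem:lift} thus holds with $K=\ell^C$. The rates in (b)
are at most $e^{j_0}\ell^Cd^{-2}$, whereas $\rho\sqrt\Theta\ge Z\ell^{-C}d^{-3}$. So
(b) holds for large $Z$, with $\chi=1$. Set $F^0=M+\Psi$.

\emph{Step 3: conclusion.}
Lemma~\ref{lem:lift} gives tameness and
$\nu[F^0]\ge\frac12\nu[M]\ge\ell^{-C}d^{-3}\jb v$. The particles that visit
$\{d\le h\}$ stay in $\{|x|\le Ch\}$. Hence $\iint_{d\le h}\sigma$ is at most
\[
 CZ\sum_{r_j\le Ch}m_j+CZ\sup_t\int_{|x|\le Ch}d^{-3}\ell^{-4}\,dx\lesssim Z|\log h|^{-2}.
\]
With \eqref{eq:lift}, this proves \eqref{eq:sing}.

The total mass is $O(Z/j_0)$. By Lemma~\ref{lem:chain} and its energy identity,
$\mathcal E(F^0(t))=4\pi Z(1+O(1/j_0))$ for all $t<T_*$. Collisions preserve mass and
energy, so $\|S^0\|=O(Z/j_0)$. For $t\ge t_j$, the energy in $\{|x|>r_j\}$ is at most
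$CZ\sum_{i\ge j_0}i^{-2}$, by Lemma~\ref{lem:chain}(iii). Take $E=4\pi Z$ and $j_0$
large.
\end{proof}

\section{A shielded pellet}\label{sec:pellet}
\subsection{Scales}
Let $\lambda$ be a large parameter, and set
\begin{gather*}
 \LL=\log\lambda,\qquad \omega=\lambda^{n_1},\qquad \mu=\omega^{-n_2},\qquad b=\mu^{n_3},\\
 \cc=\omega^{-60},\quad a_0=b^{22},\quad b_1=\mu b^{1/3},\quad b_2=b^{1/7},\quad
 \delta=\mu^{7/20},\quad \Delta=\mu^{1/100},\\
 s_0=a_0/\cc,\qquad s_1=\omega^{-C_0-4}\sqrt\mu,\qquad s_2=\sqrt\mu/\cc,\qquad s_3=\mu^{2/5}.
\end{gather*}
The pellet has mass $\mu$, radius $a_0$ and, after its release, expansion speed
$\cc$. Its wind starts at radius $b$ with speed $\omega$.

The exponents $n_1,n_2,n_3$ are fixed large, in this order. The exponent in
$\lambda^C$ depends on none of them. The exponent in $\omega^C$ does not depend on
$n_2,n_3$, and the one in $\mu^{-C}$ does not depend on $n_3$. Hence each of
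$\lambda^C$, $\omega^C$, $\mu^{-C}$ is below any prescribed power of $\omega$,
$1/\mu$, $1/b$, respectively. Multiplicative constants may depend on the $n_i$ but
not on $\lambda$. A term is \emph{negligible} if it is $O(\lambda^{-n})\Phi$ for
every $n$.

In this section we use the frame of the pellet. Time is $s\in[-1,1]$, the release
occurs at $s=0$, and $x\in\R^3$, $r=|x|$, $\hat x=x/r$.

\subsection{The core}
Define $\eta>0$, independent of $\lambda$, by $(s_1/s_0)^\eta=\omega^2$. Choose a
smooth nondecreasing $\fe(s)$, and put $\kappa=\dot\fe/\fe$. We require that
$\fe=a_0^2$ for $s\le-s_0$, that $\fe$ is constant for $s\ge s_1$, and that
\[
 \fe\asymp a_0\cc\,(1+s/s_0)^{1-\eta},\qquad \kappa\le(s_0+s)^{-1}\qquad(0\le s\le s_1).
\]
With $[s]=(s_0^2+s^2)^{1/2}$, the $n$th derivative of $\log\fe$ can be taken
$O(\LL[s]^{-n})$. Let
\[
 \ddot a=\fe^2/a^3,\quad a(-1)=a_0,\quad\dot a(-1)=0,\qquad
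 H=\dot a/a,\quad \Theta=\fe^2/a^2,\quad \varsigma=\sqrt\Theta/a .
\]
For $s\le s_0$ we have $a\asymp a_0$. Also $\dot a\lesssim a_0$ for $s\le-s_0$, and
$\dot a(s_0)\asymp\cc$. Convexity gives $a\gtrsim\cc s$, and then $\ddot a$ has
integral $O(\cc)$. Therefore
\begin{equation}\label{eq:a}
\begin{gathered}
 a\asymp a_0+\cc s_+,\qquad \dot a\lesssim\cc,\qquad \int\varsigma\,ds\lesssim1,\qquad
 \int\kappa\,ds\lesssim\LL,\\
 \sqrt\Theta\asymp\cc(1+s/s_0)^{-\eta}\ \ (0\le s\le s_1),\qquad
 \sqrt\Theta\asymp\cc\,\omega^{-2}s_1/s\ \ (s\ge s_1).
\end{gathered}
\end{equation}
Convexity also gives $H\ge(s+Cs_0)^{-1}$ for $s\ge s_0$. Together with
$(a-s\dot a)'=-s\Theta/a$, this yields
\begin{equation}\label{eq:a2}
 \int_0^1(\kappa-H)_+\,ds\lesssim1,\qquad |a-s\dot a|\lesssim\cc s_1\quad(s\ge0).
\end{equation}
Take $u=Hx$ and $y=x/a$. Then
\begin{equation}\label{eq:osc}
 \T y=\varsigma\xi,\qquad \T\xi=-\kappa\xi-\varsigma y,\qquad \dot\Theta=2(\kappa-H)\Theta .
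\end{equation}

Collisions cannot heat the dilute edge of a Gaussian cloud, so we add a light halo.
Put $\gamma=1/(\omega[s])$ and
\[
 \rho=\rho_1+\rho_2,\qquad \rho_1=\frac{m_1}{a^3}e^{-|y|^2/2},\qquad
 \rho_2=\frac{m_2}{a^3}\frac\fz{1+\fz},\qquad \fz=Ze^{-|y|^2/2},
\]
where
\[
 \dot m_1=\gamma m_1,\qquad \dot m_2=(\gamma+2\LL^{3/4}\varsigma)m_2,\qquad \dot Z=18\kappa Z .
\]
At $s=-1$ we take $m_1=\omega m_2=(2\pi)^{-3/2}\mu$ and $Z=\omega$. Let $M$ be the
Maxwellian with parameters $(\rho,u,\Theta)$, and set
$\bar\rho=\bar\zeta(|y|/\LL^{3/4})\rho$. We call $\{|y|\le2\LL^{3/4}\}$ the
\emph{core}.

\begin{lemma}[The core]\label{lem:core}
There is $B\ge0$, supported in the core, with the following properties.
\begin{enumerate}
\item[(i)] $B$ is $\bar\zeta(|y|/\LL^{3/4})\bar\zeta(|\xi|/\LL)M$ plus a corrector
bounded by $\omega^{-2}\bar\rho\,\Theta^{-3/2}\phi(\xi)$. In particular,
$\nu[B]\asymp\bar\rho\sqrt\Theta\jb\xi$ and $N(B)\lesssim\bar\rho/\sqrt\Theta$.
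\item[(ii)] On the core, $\Sr[B]\ge\omega^{-5}\gamma M$ up to a negligible term.
\item[(iii)] At each time, $\iint B=\mu(1+O(\omega^{-1/2}))$ and
$\iint B|v|^2\le\mu/\omega$.
\item[(iv)] For $s\ge s_2/2$, the term $Q(B,B)$ is negligible, and $B$ is supported in
$\{r\le s,\ |v|\le1/\omega,\ |x-sv|\le\sqrt\mu\}$. There
$B\le\omega^C\mu^{-1/2}$, $\rho\le\omega^C\mu s^{-3}$ and
$\rho/\sqrt\Theta\le\omega^C\sqrt\mu\,s^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:osc},
\[
 \T M=\Big[\sigma+\frac{\xi\cdot\mathbf f}{\sqrt\Theta}+\rho\kappa(|\xi|^2-3)\Big]\frac M\rho,\qquad
 \sigma=\gamma\rho+\rho_2\Big(2\LL^{3/4}\varsigma+\frac{18\kappa}{1+\fz}\Big),\qquad
 \frac{\mathbf f}{\sqrt\Theta}=\frac{\varsigma\rho_2\fz}{1+\fz}\,y,
\]
and $q=(\sigma+2\kappa\rho)\Theta$. Consider points of the core with $|\xi|\le\LL$.
If $\fz\le1/\LL$, then $\rho\le3\rho_2$, because $m_1\le m_2Z$. The two terms of
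$\sigma$ that contain $\rho_2$ then dominate $|\xi\cdot\mathbf f|/\sqrt\Theta$ and
$3\kappa\rho$, so $\T M\ge\gamma M$. If $s\ge s_1$, then $\kappa=0$ and
$\varsigma\lesssim\gamma/\omega$, so $\T M\ge\gamma M/2$.

Elsewhere we use Lemma~\ref{lem:lift}, with $K=\omega^2$ and
\[
 \chi=\exp\big(-((\LL\fz)^{-1}-1)_+^4-(s/s_1-1)_+^4\big),
\]
on the set $\{\fz>\LL^{-2}/2,\ s<2\LL s_1\}$. On this set $|y|\lesssim\sqrt\LL$.
Hypothesis (a) holds, since $|\mathbf f|\le\sigma\sqrt\Theta$, $q\ge\sigma\Theta$ and
$\kappa/\gamma\lesssim\omega\LL$. The rates in (b) are at most $\omega^3/[s]$. On the
other hand, $[s]\rho\sqrt\Theta\ge\omega^{-2}\mu a^{-2}\varsigma[s]$. This is at
least $\omega^{-3}\mu/a_0$ for $s\le0$, and at least
$\omega^{-5}\mu/s_1^2=\omega^{2C_0+3}$ for $s\ge0$. So (b) holds. Define
\[
 B=\bar\zeta(|y|/\LL^{3/4})\,\bar\zeta(|\xi|/\LL)\,M
 +\bar\zeta\big(1/(\LL^2\fz)\big)\,\bar\zeta\big(s/(\LL s_1)\big)\,\chi\Psi .
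\]
Each cutoff acts where the term it multiplies is negligible. Thus \eqref{eq:lift}
gives (ii), and \eqref{eq:lift2} gives (i). Since $M+\chi\Psi\ge0$, and $\Psi\ge0$
for $|\xi|\ge\LL$, we have $B\ge0$.

The halo has mass at most $\mu\omega^{-1}e^{C\LL^{3/4}}$, and
$\int\gamma\,ds\lesssim\LL/\omega$. With \eqref{eq:a}, this proves (iii). Finally,
(iv) follows from \eqref{eq:a}, \eqref{eq:a2} and
$x-sv=(a-s\dot a)y-s\sqrt\Theta\,\xi$.
\end{proof}

\subsection{The wind}
Set
\[
 z=v-\omega\hat x,\qquad \varrho=\frac{\sqrt b}{(b+r)^{3/2}},\qquad
 \iota=\zeta\Big(\frac rb\Big)\zeta\Big(\frac{r-s}b\Big),\qquad
 \mathfrak q=\frac{v\cdot\hat x}{\jb v}\Big(1-\sqrt{\frac b{b+r}}\Big).
\]
Along a ray $v\cdot\hat x$ increases, so $|z|$ decreases. The last factor of
$\mathfrak q$ is concave in $r$, vanishes at $0$, and has derivative $\varrho/2$.
Hence
\begin{equation}\label{eq:q}
 |\mathfrak q|\le1,\qquad \T\mathfrak q\ge\varrho|v|^2/(2\jb v).
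\end{equation}
The wind is
\[
 W=\iota\,\LL^2\sqrt b\,\big(b^2+|x\wedge v|^2\big)^{-3/4}e^{\mathfrak q-|z|^2}\,
 \bar\zeta(|z|/\LL)\,\bar\zeta\big(|x-sv|/(2\omega)\big).
\]
It is supported in $b+s_+\le r\le6\omega$, so it never meets the core. Its last
factor equals $1$ when $r\le1$ and $|z|\le2\LL$.

\begin{lemma}[The wind]\label{lem:wind}
One has $\T W\ge0$, $N(W)\le\omega^C\iota/r$ and $I(W)\le\omega^C\varrho$. For
$r\le1$, $\nu[W]\asymp\iota\LL^2\varrho\jb z$, and $\T W\ge Q^+(W,W)$ up to a
negligible term.
\end{lemma}
\begin{proof}
On the support of $W$ every factor is nondecreasing along rays. So \eqref{eq:q} gives
$\T W\gtrsim\omega\varrho W$. Write $z=(z_\perp,z_3)$, with $z_3$ along $\hat x$.
Since $|x\wedge v|=r|z_\perp|$,
\begin{equation}\label{eq:W}
 W\lesssim\iota\LL^2\varrho\,(b/r+|z_\perp|)^{-3/2}e^{-|z|^2}\mathbf 1_{|z|\le2\LL}.
\end{equation}
The reverse inequality holds for $r\le1$ and $|z|\le\LL$. This gives the bounds on
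$I(W)$ and $\nu[W]$. Every plane is ruled by lines orthogonal to $\hat x$. On each of
them, the singular factor in \eqref{eq:W} has integral $O((r/b)^{1/2})$. This bounds
$N(W)$.

Let $\Sigma=|z_\perp|^{-3/2}\mathbf 1_{|z|\le2\LL}$. On a plane with normal $n$, there
are orthonormal coordinates $(p_1,p_2)$ in which $|z_\perp|^2=p_1^2+(n_3p_2+c)^2$. So
the integral of $\Sigma$ over the plane is $O(\LL|n_3|^{-1/2})$. By \eqref{eq:carl},
\[
 Q^+(\Sigma,\Sigma)(z)\lesssim\LL\int\frac{\Sigma(z')\,dz'}{|z-z'|^{1/2}|z_3-z_3'|^{1/2}}\le\LL^C .
\]
Indeed, the integral in $z_3'$ is only logarithmic in $|z_\perp-z_\perp'|$.
Conservation of energy in a collision now gives
$Q^+(W,W)\le\iota\LL^C\varrho^2e^{-|z|^2}$. For $r\le1$ and $|z|\le\LL$, this is at
most $\LL^C\varrho W\le\T W$. For $|z|\ge\LL$ it is negligible.
\end{proof}

\subsection{The shield and the spray}
Particles scattered by the wind and by the core form the \emph{spray}. We bound it by
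two barriers, whose heights are set by two smooth functions of time.

The outer level $\Ao$ decreases from $\mu^{-1}$ for $s\le-\Delta/2$ to $\omega^{40}$
for $s\ge-\Delta/4$, with $|\dot A_{\rm out}|\le\mu^{-1}\Ao$. The inner level $\Ai$
is nondecreasing. It equals $a_0^{200}\fe^{20}$ for $s\le0$ and $\omega^{40}$ for
$s\ge s_0$. With $\tau=\bar\zeta(r/b-2)$, set
\[
 A=\Ao^{1-\tau}\Ai^\tau,\qquad \fa=(A/\Ao)^{3/2}.
\]
The factor $\fa\le1$ will multiply the ambient gas. It is nondecreasing in $s$ and is
bounded below by a power of $\lambda$. It equals $1$ unless $r\le4b$ and $s\le s_0$.
On the core, $A=\Ai$.

We have $0\le\partial_r\log A\lesssim\LL/b$. This derivative is supported where
$\iota=1$ and $r\le4b$. Also $|z|\ge|v|$ when $v\cdot\hat x\le0$, and
$\varrho\gtrsim\mu^{-3/2}$ for $r\le2b_1$. Lemma~\ref{lem:wind} therefore gives
\begin{equation}\label{eq:shield}
 \T\log\fa\ge-\nu[W],\qquad \T\log A\ge-\tfrac12\nu[W]\quad(r\le2b_1).
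\end{equation}

Let $\bar\Theta(s)=\Theta(\min\{s,s_2\})$. The barriers are
\[
 h^w=Ae^{\mathfrak q}\phi(z),\qquad
 h^c=\omega^{21}\Ai e^{\Upsilon(s)}\big(\bar\Theta+\Theta|\xi|^2+\LL^{-3/2}\Theta|y|^2\big)^{-10},
\]
where $\Upsilon(-1)=0$ and
\[
 \dot\Upsilon=10\LL^{3/4}\varsigma+20(\kappa-H)_+\mathbf 1_{s\ge0}
 +\LL\sup_x\rho\;\bar\Theta\Theta^{-1/2}\mathbf 1_{s\ge s_2/2}.
\]
By \eqref{eq:a}--\eqref{eq:a2}, $\Upsilon\lesssim\LL^{3/4}$, so $e^\Upsilon\le\omega$.
Define the productions
\begin{align*}
 \Gamma^w&=\bar\zeta(r/b_1)\Big[\tfrac12\nu[W]+\iota\LL^3\varrho\,\bar\zeta(|z|/\LL^2)\Big]h^w,\\
 \Gamma^c&=\bar\zeta(s/s_3)\Big[\tfrac12\nu[B]+\zeta(2s/s_2)\,\LL\bar\rho\,\bar\Theta\Theta^{-1/2}\Big]h^c .
\end{align*}
Let $\nu_1\ge0$ be any additional damping rate. The spray is defined by
\begin{equation}\label{eq:spray}
 (\T+\nu[W]+\nu_1)J^w=\Gamma^w,\qquad
 \big(\T+\bar\zeta(s/s_3)\nu[B]+\nu_1\big)J^c=\Gamma^c,
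\end{equation}
with zero data at some time in $[-1,-\Delta]$.

\begin{lemma}[The spray]\label{lem:spray}
\begin{enumerate}
\item[(i)] $J^w\le h^w$ for $r\le2b_1$, and $J^c\le h^c$ everywhere.
\item[(ii)] $J^c\le\omega^C\phi$ and $J^w+J^c\le\mu^{-C}\fa^{1/2}\phi$.
\item[(iii)] $J^c\preceq\frac14h^w$ where $\iota>0$, and $J^w\preceq\frac14h^c$ on the
core.
\end{enumerate}
\end{lemma}
\begin{proof}
The factor $\phi(z)$ increases along rays, and $|v|\ge\omega/2$ when $|z|\le2\LL^2$.
So \eqref{eq:q} and \eqref{eq:shield} give $(\T+\nu[W])h^w\ge\Gamma^w$ for
$r\le2b_1$. A ray enters this ball at most once, and $J^w=0$ when it does.

By \eqref{eq:osc}, $\mathcal X=|\xi|^2+\LL^{-3/2}|y|^2$ satisfies
$\T\mathcal X\le\LL^{3/4}\varsigma\mathcal X$. For $s\le0$, the height
$\Ai\Theta^{-10}=a_0^{200}a^{20}$ is nondecreasing. Hence $\T\log h^c$ is at least
the last term of $\dot\Upsilon$, and $h^c$ is a supersolution of the second equation
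in \eqref{eq:spray}. This proves (i).

Outside the supports of the productions, the sprays decrease along rays. We have
$h^w\lesssim\omega^{20}A\phi$. On the core,
$h^c\lesssim\omega^{22}\Ai\bar\Theta^{-10}\phi$. For $s\ge0$,
$\bar\Theta\ge\omega^{-C}$. For $s\le0$, $\bar\Theta\gtrsim a_0^2$ and
$\Ai\le a_0^{200}$, so $\bar\Theta^{-10}\le\Ai^{-1/4}$. Since $\Ai$ is nondecreasing,
(ii) follows.

For (iii), let $r\ge b+s_+$, and consider a ray that last met the core at a time
$s'\le s$.
\begin{itemize}
\item If $s'\le-s_0$, its speed is at least $b/4$, while $|u|\lesssim\LL a_0$ on the
core. It carries at most $C\omega^{22}\Ai b^{-20}\phi$. Such rays lie in a cone of
angle $C\LL a_0/b$.
\item If $s'\ge-s_0$, the core then had radius $O(\LL\cc r)$, and the speed is at
least $\frac14$. The ray carries at most $C\omega^{22}\Ai\phi$. Such rays lie in a
cone of angle $C\LL\cc$.
\end{itemize}
By Lemma~\ref{lem:coll}(iv), $N(J^c)\le\omega^{23}(b+\cc)\Ai$. This suffices, since
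$h^w\gtrsim\omega^{-20}\Ai\phi$.

On the core, $h^c\gtrsim\omega^{21}\Ai\phi$. So it is enough to show that
$N(J^w)\lesssim\omega^{20}\Ai$ there. For $r\le2b_1$ this follows from (i). Otherwise
$s\ge s_0$ and $\Ai=\omega^{40}$. Rays that left $\{r\le2b_1\}$ after time
$-\Delta/4$ carry $O(\omega^{60})\phi$. The others have speed at most $8r/\Delta$ and
lie in a cone of angle $Cb_1/r$. They contribute at most
$\mu^{-C}\min\{r/\Delta,b_1/r\}\le1$ to $N(J^w)$.
\end{proof}

In the next statement, $X$ stands for the ambient gas and $V$ for the winds of other
pellets.

\begin{proposition}[Absorption of the ambient gas]\label{prop:absorb}
At a point $(s,x)$, let $X,V\ge0$ satisfy $N(X)\le\omega^{-21}\Ao$ and
$I(V)\le\mu^{-C}\sqrt b$. Put $Y=J^w+J^c+\fa X$. Then
\begin{alignat}{2}
 2Q^+(W,Y+\fa V)&\le\Gamma^w&\qquad&\text{if }r\le b_1,\label{eq:absW}\\
 2Q^+(B,Y+\fa V)&\le\Gamma^c+\omega^{-5}\gamma M&&\text{if }s\le s_3.\label{eq:absB}
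\end{alignat}
\end{proposition}
\begin{proof}
We have $\fa X\preceq\omega^{-21}A\phi$. By Lemma~\ref{lem:spray},
$Y\preceq\frac32h^w$ where $\iota>0$ and $r\le b_1$. Apply
Lemma~\ref{lem:coll}(ii) in the variable $z$, and use \eqref{eq:W}:
\[
 2Q^+(W,Y)\le\big(\tfrac38\nu[W]+C\iota\LL^2\varrho\,\mathbf 1_{|z|\le\LL^2}\big)h^w .
\]
By Lemma~\ref{lem:coll}(iii),
$Q^+(W,\fa V)\le\mu^{-C}\fa\iota\sqrt b\,r^{-1}\Phi\le\mu^{-C}\sqrt{b_1}\,\nu[W]h^w$.
This proves \eqref{eq:absW}.

On the core, $Y\preceq\frac32h^c$. There $h^c$ is a multiple of $\phi((v-u)/k)$, with
$\bar\Theta\le k^2\le5\bar\Theta$. We apply the rescaled Lemma~\ref{lem:coll}(ii) to
the Maxwellian part of $B$, and the rescaled Lemma~\ref{lem:coll}(iii) to the
corrector. This gives
\[
 2Q^+(B,Y)\le\tfrac25\nu[B]h^c+\mathsf R,\qquad
 \mathsf R\lesssim\bar\rho\,\bar\Theta\Theta^{-1/2}h^c .
\]
For $s\ge s_2$, the second term of $\Gamma^c$ absorbs $\mathsf R$. For $s\le s_2$,
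the bound on $\mathsf R$ has an extra factor $e^{-c|\xi|^2}$. Hence
$\mathsf R\le\frac1{20}\nu[B]h^c$ outside a fixed ball in $\xi$. Inside that ball,
$\mathsf R\lesssim\omega^{22}\Ai\Theta^{-8}M$. This is below $\omega^{-5}\gamma M$.
Indeed, $\Ai\Theta^{-8}\le a_0$ for $s\le0$, while $\Ai\Theta^{-8}\le\omega^C$ and
$\gamma\gtrsim1/(\omega s_2)$ for $0\le s\le s_2$.

Finally, $Q^+(B,\fa V)\le\mu^{-C}\sqrt b\,\fa\bar\rho\,\Theta^{-1/2}\Phi$, whereas
$\nu[B]h^c\ge\bar\rho\sqrt\Theta\,\Ai\Phi$. The ratio is at most
$\mu^{-C}\sqrt b\,\fa/(\Ai\Theta)$. For $s\le0$, $\fa/\Ai\le\Ai^{1/2}\le\Theta$. For
$0\le s\le s_3$, $\fa\le\Ai$ and $\Theta\ge\mu$. The ratio is thus $o(1)$, which
proves \eqref{eq:absB}.
\end{proof}

\section{Moving the source into the initial datum}\label{sec:step}
Fix a singular supersolution $F^0$. Let $\mathfrak S(\lambda)$ be the set of
functions that equal $F^0$ on $\{d\le1/\lambda\}$ and are
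$(2\lambda)^{\mathsf A}$-tame elsewhere. If $F^0$ is regular, every set of the form
$\{d\le h\}$ in this section and the next is to be read as empty. The steps that
concern such sets are then omitted.

\begin{proposition}[Reduction of the source]\label{prop:step}
There are $n\ge2$ and $\lambda_*$, depending only on $\mathsf A$, with the following
property. For $\lambda\ge\lambda_*$ and $G\in\mathfrak S(\lambda)$, with source $S$,
there is $G'\in\mathfrak S(\lambda^n)$, with source $S'$, such that for
$\psi\in\{1,\jb v^2\}$,
\begin{align}
 \iiint S'\psi&\le\iiint_{d\le1/\lambda}S^0\psi+\lambda^{-1},\label{eq:step1}\\
 \sup_t\iint|G'-G|\psi&\le2\iiint(S-S')\psi+\lambda^{-1}.\label{eq:step2}
\end{align}
\end{proposition}

\subsection{The background}
Let $\theta=\lambda^{-\mathsf A-3}$. The part of the source that we remove is
\[
 S_0=(1-\theta)\,\zeta\big((T_*-t)/\theta\big)\,\bar\zeta(\theta|v|)\,S .
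\]
By \eqref{eq:tame},
\begin{equation}\label{eq:left}
 \iiint(S-S_0)\psi\le\iiint_{d\le1/\lambda}S^0\psi+\lambda^{-2}.
\end{equation}
Until Section~\ref{sec:finish} we work in $\{d\ge\theta/50\}$. There $G$ is
$\lambda^C$-tame and $S-S_0\ge\lambda^{-C}\Phi$. To integrate along rays that leave
this set, we replace $G$ on its complement by an extension that obeys the first and
third bounds of \eqref{eq:tame} with $\Lambda=\lambda^C$. All inverses below have
zero data at $t=0$. Set
\[
 \nu_0=(1-\omega^{-1/4})\nu[G],\qquad g_0=(\T+\nu_0)^{-1}S_0,\qquad
 U=G-g_0+\omega^{-1/4}(\T+\nu_0)^{-1}(G\nu[G]).
\]
Then
\begin{equation}\label{eq:U}
 (\T+\nu_0)U=Q^+(G,G)+S-S_0,\qquad 0\le U-(G-g_0)\le\lambda^C\omega^{-1/4}\phi .
\end{equation}
A ray that reaches $\{d\le\theta/25\}$ has crossed the layer
$\{\theta/25\le d\le\theta/10\}$. (If $T_*\le\theta$, then $S_0=0$ and we take
$G'=G$.) Since $|\T d|\lesssim\jb v$, the first bound in \eqref{eq:sing} gives, over
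this crossing,
\begin{equation}\label{eq:curtain}
 \int\nu_0\,dt\gtrsim1/\theta .
\end{equation}
So $g_0$ is negligible on such a ray. On every other ray, the equation in
\eqref{eq:U} has held since $t=0$. In both cases $U\ge\lambda^{-C}\phi$.

Let $\hat\zeta(t)$ rise smoothly from $0$ to $1$ between $T_*-\frac78\theta$ and
$T_*-\frac34\theta$. Put
\[
 \bar\nu=(1-\hat\zeta)\jb v/\omega+\hat\zeta\nu_0,\qquad\text{so that}\qquad
 \jb v/\omega\le\bar\nu\le\nu_0 .
\]

\subsection{Placement of the pellets}
The release times are the positive multiples of $\Delta$ not exceeding $T_*-\theta$.
A pellet $j$ is a triple $(t_j,x_j,v_j)$, with $t_j$ a release time and
$|v_j|\le2/\theta$. We lift everything to $\R^3$ and regard periodic copies as
distinct pellets. A subscript $j$ on an object of Section~\ref{sec:pellet} means that
it is evaluated at $(t-t_j,\,x-x_j-(t-t_j)v_j,\,v-v_j)$. The letters $s$ and $r$ refer
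to this frame. Changing the frame alters $\phi$, $N$ and $I$ by factors of at most
$\omega$.

We damp the objects as follows, with integrals taken along backward rays. We multiply
$B_j$ by $\exp(-\int\zeta(s/\Delta)\nu_0)$ and $W_j$ by $\exp(-\int\hat\zeta\nu_0)$.
In \eqref{eq:spray} we take $\nu_1=\fa_j\bar\nu$ and use the damped wind. Nothing
changes in $B_j$ or $W_j$ while $s\le\Delta$, so Section~\ref{sec:pellet} still
applies. A ray spends time at most $8b/|v-v_j|$ in $\{\fa_j<1\}$. Hence
\begin{equation}\label{eq:damp}
 \int_{t'}^t\fa_j\bar\nu\ge(t-t')\jb v/\omega-1 .
\end{equation}
Thus sums over periodic copies converge, and cost at most a factor $\omega^C$.

A core is \emph{active} if $s\le s_3$, \emph{young} if $s_3<s\le\Delta$, and
\emph{old} if $s>\Delta$. Let $B^y$ and $B^o$ be the sums of the young and the old
$B_j$. At a given time, all young cores have the same age $s$. We set
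$\beta(t)=\sqrt\mu\,s^{-2}$ when $s\in(s_3,\Delta]$ is the time since a release time,
and $\beta(t)=0$ otherwise. Define
\[
 \mathcal U_j=\{r\le b_2,\ s\le b_2\},\qquad \mathcal N_j=\{r+|s|\le\delta/\omega\},
\]
and, with $\bar s=|s|+8s_2$,
\[
 e_j=\jb v\big(\mu s^{-3}\mathbf 1_{s_3\le s\le\Delta,\ r\le s}+\mathbf 1_{\mathcal N_j}\big),\qquad
 e_j'=\big(\sqrt\mu\,\bar s^{-2}+\jb v\mu\bar s^{-3}\big)\mathbf 1_{r\le\bar s\le4s_3}.
\]
In these formulas and in \eqref{eq:extra} below, each sharp cutoff stands for a
Lipschitz majorant, supported where the defining inequalities hold up to a factor
$2$. Put $\mathcal R[e]=(\T+\jb v/\omega)^{-1}(e\phi)$.

A ray spends time at most $\min\{1,2R/|v-v_j|\}$ in $\{r\le R\}$. A dyadic
decomposition in $s$, together with Lemma~\ref{lem:coll}(iv), gives
$N(\mathcal R[e_j])\le\omega^C(\mu/s_3^2+\delta)$ and
$\mathcal R[e_j']\le\omega^C\phi$. Seen from a point outside $\mathcal N_j$, the
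velocities of the rays that meet the support of $e_j'$ lie in a cone or a ball of
size $C\omega s_3/\delta$. Therefore
\begin{equation}\label{eq:single}
 N(\mathcal R[e_j])\le\omega^C\mu^{1/5}\ \text{ everywhere},\qquad
 N(\mathcal R[e_j'])\le\omega^C\mu^{1/20}\ \text{ outside }\mathcal N_j .
\end{equation}

\begin{lemma}[Equidistribution]\label{lem:random}
There is a family of at most $\omega/\mu$ pellets per period such that:
\begin{enumerate}
\item[(i)] any two centers stay $\mu^2$ apart, and at the release of a pellet every
other center is at distance at least $\delta$;
\item[(ii)] over one period, $\mu\sum_j\psi(v_j)=\iiint S_0\psi+O(\omega^{-1})$;
\item[(iii)] $B^o\preceq g_0+\omega^{-1/3}\phi$ and
$\nu[B^o]\ge\nu[g_0]-\omega^{-1/3}\jb v$;
\item[(iv)] $N(B^y)\le\omega^C(\beta+\Delta)$;
\item[(v)] $N\big(\sum_{j:\,(t,x)\notin\mathcal N_j}\mathcal R[e_j+e_j']\big)\le\omega^C\Delta$.
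\end{enumerate}
\end{lemma}
\begin{proof}
At each release time $t'$, take an independent Poisson process on
$\mathbb T^3\times\R^3$ with intensity $\mu^{-1}\Delta S_0(t',x,v)$. Consider a sum
over the points, with terms in $[0,k]$ and mean $m$. By Bernstein's inequality, it
differs from $m$ by at most $\LL^2(\sqrt{km}+k)$, except with probability
$2e^{-c\LL^2}$.

We apply this to the plane integrals in (iii)--(v), divided by that of $\phi$. In (v)
we truncate each term at the bound \eqref{eq:single}. For the plane
$\{v\cdot n=p\}$, these terms are Lipschitz in $(t,x,n,\arctan p)$, on each time
interval where the classes of cores do not change. Their Lipschitz constants are
powers of $\lambda$. For (v), this holds because $\mathcal R[e]/\phi$ is Lipschitz in
$(t,x,v/\jb v,1/\jb v)$. A union bound over a net of polynomial size therefore makes
the estimate uniform.

It remains to identify $k$ and $m$. By Lemma~\ref{lem:core}(iii)--(iv), the cores
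released at $t'$ have, at ages $t-t'\ge s_3$, the mean
\[
 \Delta\,e^{-\int_{t'}^t\nu_0}\big[S_0(t',x-(t-t')v,v)+O(\lambda^C\omega^{-1/2})\big]\mathbf 1_{|v|\le3/\theta}.
\]
For $B^o$, the sum of these is a Riemann sum for $g_0$, with error
$\lambda^C\omega^{-1/2}\phi$, and $k=\omega^C\sqrt\mu/\Delta^2$. For $B^y$,
$m\le\lambda^C\Delta$ and $k=\omega^C\beta$. For (v), $k=\omega^C\mu^{1/20}$ and
\[
 \mathbb E\sum_j(e_j+e_j')\le\omega^C\Delta\Big(\jb v+\mu^{-1/2}s_3\sum_{t'}\mathbf 1_{|t-t'|\le8s_3}\Big),
\]
so $m\le\omega^C(\Delta+\mu^{-1/2}s_3^2)\le\omega^C\Delta$. Statement (ii) is treated
in the same way.

Now delete every pellet involved in a violation of (i). The expected number deleted
is at most $\omega^C\mu^{-2}(\mu^4+\delta^3)$. By Markov's inequality, we may assume
that the number is at most $\omega^C\mu^{-19/20}$. Deletion preserves (ii) and all
upper bounds. It lowers $\nu[B^o]$ by at most $\omega^C\mu^{1/20}\Delta^{-3}\jb v$,
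which is allowed in (iii).
\end{proof}

By (i), the sets $\mathcal U_j\cup\mathcal N_j$ are pairwise disjoint. Each contains
the core of its pellet while that core is active.

\subsection{The new supersolution}
All remaining errors are covered by
\begin{equation}\label{eq:extra}
 J^e=(\T+\bar\nu)^{-1}\Gamma^e,\qquad
 \Gamma^e=\omega^{C_2}\Big(\sum_je_j+\mu^{-1/20}\beta\Big)\phi+\mu^{-C_3}\sum_j\mathbf 1_{\mathcal U_j}\Phi .
\end{equation}
The large constant $C_2$ is fixed before $n_2$, and $C_3$ is fixed before $n_3$. With
$\fa=\prod_j\fa_j$, set
\[
 F=\fa\,(U+J^e)+\sum_j\frac\fa{\fa_j}\big(B_j+W_j+J^w_j+J^c_j\big).
\]

\begin{lemma}[Smallness of the spray]\label{lem:small}
At every point $(t,x)$,
\[
 N(J^e)+N\Big(\sum_{j:\,(t,x)\notin\mathcal U_j}J^w_j\Big)
 +N\Big(\sum_{j:\,(t,x)\notin\mathcal U_j\cup\mathcal N_j}J^c_j\Big)\le\omega^{-1}.
\]
\end{lemma}
\begin{proof}
In $N(J^e)$, the terms $e_j$ contribute at most $\omega^C\Delta$, by
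\eqref{eq:single} and Lemma~\ref{lem:random}(v). The term $\beta$ contributes at most
$\omega^C\mu^{-1/20}\sqrt\mu/(s_3\Delta)=\omega^C\mu^{1/25}$. The sets $\mathcal U_j$
contribute at most $\mu^{-C}b_2$, by the last bound in Lemma~\ref{lem:coll}(iv).

The spray $J^w_j$, and the part of $J^c_j$ produced at times $s\le0$, live on rays
that met $\{r\le2b_1,\ s\le2b_1\}$. Seen from outside $\mathcal U_j$, their
velocities lie in a cone or a ball of size $C(b_1/b_2)^{1/2}$. These terms contribute
at most $\mu^{-C}(b_1/b_2)^{1/2}$ in total.

The rest of $J^c_j$ is at most $\omega^C\mathcal R[e_j']$. Indeed,
$\Gamma^c_j\le\omega^Ce_j'\phi$ for $s\ge2s_2$, by Lemma~\ref{lem:core}(iv). When a
ray meets the core at a time $0\le s\le2s_2$, it has $J^c_j\le\omega^C\phi$ and
$\mathcal R[e_j']\ge\omega^{-C}\phi$. Inequality \eqref{eq:damp} propagates both
comparisons. Now use Lemma~\ref{lem:random}(v).
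\end{proof}

\begin{lemma}[Positivity of the source]\label{lem:pos}
On $\{d\ge\theta/50\}$, $\Sr[F]\ge\lambda^{-C}\fa\,\Phi$.
\end{lemma}
\begin{proof}
We compare $\T F+F\nu[F]$ with $Q^+(F,F)$. By \eqref{eq:U} and
Lemma~\ref{lem:random}(iii),
\begin{equation}\label{eq:freq}
 \nu[U+B^o]\ge\nu_0,\qquad U+B^o\preceq G+\lambda^C\omega^{-1/4}\phi .
\end{equation}
Negligible terms are dominated by the asserted lower bound, and we omit them.

\emph{Case 1: the point lies in some $\mathcal U_j$.}
Then $\fa=\fa_j$, $\hat\zeta=0$, and
\[
 F=B_j+W_j+Y+\fa V,\qquad Y=J^w_j+J^c_j+\fa X .
\]
Here $V$ is the sum of the other winds. The term $X$ is the sum of $U$, $J^e$, $B^y$,
$B^o$ and the other sprays. The other centers are at distance at least $\mu^2/2$, so
$I(V)\le\mu^{-C}\sqrt b$ and $N(V)\le\mu^{-C}$. By \eqref{eq:freq} and
Lemmas~\ref{lem:random} and~\ref{lem:small}, $N(X)\le\lambda^C+\omega^C\beta$. Always
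$\beta\le\mu^{-3/10}$, and $\beta\le4\sqrt\mu/\Delta^2$ if $s\ge-\Delta/2$. So
Proposition~\ref{prop:absorb} applies.

Each summand of $X$ has a nonnegative production. We claim that the damping terms in
their equations add up to at most $\frac12\mu^{-C_3}\Phi$. Consider first the part of
$J^e$ produced by the sets $\mathcal U_i$. It is at most $\mu^{-C_3}\Phi$, and its
rate is $\jb v/\omega$. This suffices for $|v|\le\sqrt\omega$. For
$|v|\ge\sqrt\omega$, that part is at most $\mu^{-C}b_2\phi$. Every other damping term
is bounded by $\mu^{-C}\Phi$, with $C$ independent of $C_3$. This proves the claim,
and so $\T X\ge\frac12\mu^{-C_3}\Phi$.

We also have $\T V\ge0$ and $\nu[F]\ge\nu[B_j]+\nu[W_j]+\fa\nu_0$. By
\eqref{eq:shield} and \eqref{eq:spray},
\[
 \T F+F\nu[F]\ge\T B_j+B_j\nu[B_j]+\T W_j+\Gamma^w_j+\Gamma^c_j+\tfrac12\mu^{-C_3}\fa\,\Phi .
\]

We now go through the gain terms. The self-interactions of $B_j$ and $W_j$ are
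covered by Lemmas~\ref{lem:core}(ii) and~\ref{lem:wind}, and $Q^+(B_j,W_j)=0$. The
margin in Lemma~\ref{lem:core}(ii), together with $\Gamma^c_j$, covers
$2Q^+(B_j,Y+\fa V)$. The production $\Gamma^w_j$ covers $2Q^+(W_j,Y+\fa V)$ for
$r\le b_1$. For $r\ge b_1$ we have $\fa=1$ and $I(W_j)\le\mu^{-C}$, so that term is
at most $\mu^{-C}\fa\Phi$. Finally, Lemma~\ref{lem:spray}(ii) gives
$N(Y+\fa V)\le\mu^{-C}\fa^{1/2}$. So the self-interaction of $Y+\fa V$ is also at
most $\mu^{-C}\fa\Phi$. These exponents do not depend on $C_3$, because $J^e$ enters
only through $N(J^e)\le1$. A large $C_3$ gives $\Sr[F]\ge\fa\Phi$.

\emph{Case 2: the point lies in no $\mathcal U_j$.}
Then $\fa=1$ and
\[
 F=B^a+B^y+V+Y,\qquad V=\sum_jW_j,\qquad Y=U+B^o+J^e+\sum_j(J^w_j+J^c_j).
\]
Here $B^a$ is the active core at this point, if there is one. In that case $B^y=0$.
By \eqref{eq:freq}, the damping rate of each summand is at most $\nu[F]$. Hence
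\[
 \T F+F\nu[F]\ge Q^+(G,G)+S-S_0+\Gamma^e+\sum_j\Gamma^c_j+\Sr[B^a]+Q^+(B^a,B^a)
 +\sum_{j\ \rm young}Q^+(B_j,B_j).
\]
There are four groups of remaining gain terms.

\emph{The active core.} If $B^a=B_j$, the point lies in $\mathcal N_j$, and $W_j=0$
there. Proposition~\ref{prop:absorb} applies with $X=Y-J^w_j-J^c_j$. It gives
$2Q^+(B^a,Y+V)\le\Gamma^c_j+\Sr[B^a]$.

\emph{The winds.} Each wind present is at distance at least $b_2$ from its center.
By Lemma~\ref{lem:wind},
$Q^+(V,V+2Y+2B^y)\le\mu^{-C}\sqrt b\,b_2^{-5/2}\Phi\le\omega^{-1}\Phi$.

\emph{The bulk.} Outside the sets $\mathcal N_j$, \eqref{eq:freq} and
Lemma~\ref{lem:small} give $Y\preceq G+\omega^{-1/5}\phi$. By
Lemma~\ref{lem:coll}(i), applied twice,
\[
 Q^+(Y,Y)\le Q^+(G,G)+\lambda^C\omega^{-1/5}\Phi .
\]
In $\mathcal N_j$ we have $N(Y)\le\omega^C$, so $Q^+(Y,Y)\le\omega^Ce_j\phi$.

\emph{The young cores.} They have speeds at most $\lambda^C$, so
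$I(B^y)\le\lambda^CN(B^y)$. By Lemma~\ref{lem:coll}(ii),
\[
 Q^+(B^y,Y)\le\omega^C\big(\nu[B^y]+I(B^y)\big)\phi\le\omega^C\Big(\sum_je_j+\beta+\Delta\Big)\phi .
\]
At age $s$, the function $B_j(t,x,\cdot)$ has mass at most $\omega^C\mu s^{-3}$. It
is supported in the ball of radius $\sqrt\mu/s$ around $(x-x_j)/s$. These centers are
$\delta/s$ apart. Given $v$, let $k$ be the index of the nearest center whose $B_k$ is
present. Then $(B^y-B_k)*|v|^{-1}\le\omega^C\mu/\delta^3=\omega^C\mu^{-1/20}$ at $v$.
By \eqref{eq:carl} and Lemma~\ref{lem:random}(iv),
\[
 \sum_{i\ne j}Q^+(B_i,B_j)\le2Q^+(B^y-B_k,B^y)
 \le\omega^C(\beta+\Delta)\min\{\beta+\Delta,\mu^{-1/20}\}\phi
 \le\omega^C(\Delta+\mu^{-1/20}\beta)\phi .
\]

These exponents do not depend on $C_2$. So $\Gamma^e$ absorbs the terms that contain
$e_j$ or $\beta$. The other errors add up to at most $\frac12(S-S_0)$. Thus
$\Sr[F]\ge\frac12(S-S_0)\ge\lambda^{-C}\Phi$.
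\end{proof}

\subsection{Completion of the step}\label{sec:finish}
\begin{proof}[Proof of Proposition~\ref{prop:step}]
In $\{d\le\theta/10\}$, the productions $S_0$, $\Gamma^e$, $\Gamma^w_j$, $\Gamma^c_j$
vanish. Every core, wind and spray is damped there at a rate of at least $\nu_0$. By
\eqref{eq:U} and \eqref{eq:curtain}, $|F-G|\le\lambda^C\omega^{-1/4}\phi$ for
$\theta/50\le d\le\theta/25$. With the original $G$, set
\[
 G'=G+\zeta(50d/\theta)(F-G).
\]
In that layer, $S'$ differs from a convex combination of $S$ and $\Sr[F]$ by
$O(\lambda^C\omega^{-1/4})\Phi$. So the lower bound of Lemma~\ref{lem:pos} holds for
$S'$. Also $G'\ge\lambda^{-C}\fa\phi$ on $\{d\ge\theta/50\}$.

We check the upper bounds in \eqref{eq:tame}. The functions $B$, $W$ and $\fa$, and
their first two derivatives, are bounded by fixed powers of $\lambda$. For the
corrector in $B$, Lemma~\ref{lem:lift} supplies the velocity weights; the rest of $B$,
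and $W$, have bounded velocity support. Every other term has the form
$(\T+\tilde\nu)^{-1}\Gamma$. Up to fixed powers of $\lambda$, it has
$\Gamma\lesssim\Phi$, $|\nabla\Gamma|\lesssim\jb v^2\Phi$ and
$\tilde\nu+|\nabla\tilde\nu|\lesssim\jb v$. By \eqref{eq:damp}, integration along rays
gains one power of $\jb v$. So such a term is $\lesssim\phi$, its gradient is
$\lesssim\jb v^2\phi$, and its image under $\T$ is given by the equation. With
Lemma~\ref{lem:coll}(iii), whose proof also applies to the exponent $18$, this yields
$G'\in\mathfrak S(\lambda^n)$ for a fixed $n$.

It remains to count mass and energy. At a given time, the winds, the sprays, $J^e$
and the effect of $\fa$ contribute at most $\lambda^{-3}$ in $L^1_2$. This follows
from Lemmas~\ref{lem:coll}(i), \ref{lem:wind}, \ref{lem:spray}(ii)
and~\ref{lem:small}. Indeed, the sections of the sets $\mathcal U_j$ have total
volume at most $\mu^{-C}b_2^3$, and those of the sets $\mathcal N_j$ at most
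$\omega\mu^{1/20}$. By Lemmas~\ref{lem:core}(iii) and~\ref{lem:random}(ii), the cores
have $\psi$-moment at most $\iiint S_0\psi+\lambda^{-3}$. At $t=0$ they have at least
$\iiint S_0\psi-\lambda^{-3}$. Also $\iint g_0\psi\le\iiint S_0\psi$. Hence
\[
 \sup_t\iint|G'-G|\psi\le2\iiint S_0\psi+\lambda^{-2},\qquad
 \iint(G'-G)(0)\,\psi\ge\iiint S_0\psi-\lambda^{-2}.
\]
Near $T_*$ all cores are old, and \eqref{eq:freq} gives
$\iint(G'-G)\psi\le\lambda^{-2}$. Since $\psi$ is a collision invariant,
\[
 \iiint(S-S')\psi\ge\iiint S_0\psi-2\lambda^{-2}.
\]
This proves \eqref{eq:step2} and, with \eqref{eq:left}, also \eqref{eq:step1}.
\end{proof}

\section{The renormalized limit and the loss of energy}\label{sec:limit}
\begin{proof}[Proof of Theorem~B]
Take $\lambda_0\ge1/T_*$ large and $\lambda_{m+1}=\lambda_m^n$. Starting from
$F_0=F^0\in\mathfrak S(\lambda_0)$, Proposition~\ref{prop:step} gives
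$F_m\in\mathfrak S(\lambda_m)$, with sources $S_m\ge0$. The bounds \eqref{eq:step2}
telescope:
\[
 \sum_m\sup_{t<T_*}\|F_{m+1}(t)-F_m(t)\|_{L^1_2}\le2\|S^0\|+\sum_m\lambda_m^{-1}\le3\|S^0\| .
\]
So $F_m$ converges uniformly in $L^1_2$ to some $f$ that obeys the stated estimate. By
\eqref{eq:step1} and \eqref{eq:sing},
\begin{equation}\label{eq:Sm}
 \|S_m\|\to0,\qquad \iiint S_m\lesssim(\log\lambda_m)^{-2}.
\end{equation}
On $[0,T_*)$, the limit therefore conserves total energy, and it conserves mass and
momentum locally.

\emph{Entropy.}
Let $P_m=|F_{m+1}(0)-F_m(0)|$. Then $P_m\le(2\lambda_{m+1})^{\mathsf A}$. By
\eqref{eq:step2} with $\psi=1$, $\|P_m\|_{L^1}\lesssim(\log\lambda_m)^{-2}$. By
convexity,
\[
 \iint\Big(\sum_mP_m\Big)\log_+\Big(\sum_mP_m\Big)\le\sum_m\iint P_m\log_+(2^{m+1}P_m)
 \lesssim\sum_m\frac1{\log\lambda_m}<\infty .
\]
Thus the data $F_m(0)$ have a common majorant with finite mass, energy and entropy.
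In particular, $\mathcal H(F_m(0))\to\mathcal H(f(0))<\infty$. For
$t\le T_*-1/\lambda_m$, the bounds \eqref{eq:tame} justify the identity
\[
 \mathcal H(F_m(t))+\int_0^t\mathcal D(F_m)=\mathcal H(F_m(0))+\int_0^t\!\!\iint S_m(1+\log F_m).
\]
The last term is at most $C\log\lambda_m\iiint S_m$, which tends to zero by
\eqref{eq:Sm}. Fatou's lemma gives the entropy inequality for $f$ on $[0,T_*)$.

\emph{The equation.}
Along a subsequence, $F_m\to f$ in $L^1(\jb v^2dv)$ for almost every $(t,x)$. So the
gain and loss terms converge in measure. The functions
$F_m\nu[F_m]/(1+F_m)\le\nu[F_m]$ are locally equi-integrable. The same holds for
$Q^+(F_m,F_m)/(1+F_m)$, by the elementary inequality of \cite{DL89},
\[
 Q^+(F,F)\le kF\nu[F]+\frac{C}{\log k}\,\mathfrak d(F)\qquad(k>1).
\]
Here $\mathfrak d(F)\ge0$ is the density of $\mathcal D(F)$. By Vitali's theorem we
may pass to the limit in
$\T\log(1+F_m)=(Q(F_m,F_m)+S_m)/(1+F_m)$.

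\emph{Continuation.}
The same inequality shows that the renormalized gain and loss terms of $f$ are
integrable on $[0,T_*)\times\mathbb T^3\times\{|v|\le R\}$, for every $R$. Hence
$\log(1+f(t))$ converges in $L^1_{\rm loc}$ as $t\uparrow T_*$. By the energy and
entropy bounds, $f(t)$ converges in $L^1$. The limit $f(T_*)$ has the same mass and
momentum. It satisfies the energy and entropy inequalities, by lower semicontinuity.
Continue $f$ by any DiPerna--Lions solution with datum $f(T_*)$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Take $F^0$ and $E$ from Theorem~C, with a small parameter $\e'$, and take $f$ from
Theorem~B. The energy of $f$ is constant on $[0,T_*)$ and is at least $(1-4\e')E$. For
every $h>0$, Fatou's lemma gives
\[
 \iint_{|x|>h}f(T_*)|v|^2\le\limsup_{t\uparrow T_*}\iint_{|x|>h}F^0(t)|v|^2+3\e'E\le4\e'E .
\]
Let $h\downarrow0$. Then $\mathcal E(f(t))\le\mathcal E(f(T_*))\le4\e'E$ for
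$t\ge T_*$. It remains to choose $\e'$ with $4\e'/(1-4\e')\le\e$.
\end{proof}

\appendix
\section{Auxiliary analytic arguments}\label{sec:app}
\begin{proof}[Proof of Lemma~\ref{lem:lift}]
Let $\mathcal L\psi=\psi\nu[\M]+\M\nu[\psi]-2Q^+(\M,\psi)$. We use one classical fact
\cite{Grad,Caflisch}. If $h$ is orthogonal to $1,\xi,|\xi|^2$ and
$|h|\le\jb\xi^{-2}\M^{1/2}$, then $\mathcal L\psi=h$ has a solution, linear in $h$,
with $|\psi|\le C\M^{1/2}$. Below, the exponents $C$ do not depend on $C_0$.

\emph{A positive source with the right moments.}
Put $\epsilon=1/(3K)$. The function $(P-\epsilon)\M$ has mass $1-\epsilon$. By (a),
its centered second moment lies between $1/(2K)$ and $CK$, and its mean is $O(K)$.
Let $\M_1$ be the Maxwellian with the same five moments.

\emph{Inversion.}
We solve $\mathcal L\psi_0=\M_1-(P-\epsilon)\M$ by Caflisch's splitting
\cite{Caflisch}. By Lemma~\ref{lem:coll}(ii) with exponent $100$, there is a fixed
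$R$ for which
\[
 \nu[\M]\psi_+=\M_1+2\,\mathbf 1_{|\xi|>R}\,Q^+(\M,\psi_+)
\]
has a solution $0\le\psi_+\le K^C\jb\xi^{-100}$, given by the Neumann series. The
function $\M_1-(P-\epsilon)\M-\mathcal L\psi_+$ is orthogonal to the invariants and is
bounded by $K^C\jb\xi^3\M$. Let $\psi_1$ be its preimage under $\mathcal L$, and put
$\psi_0=\psi_++\psi_1$. Then
\[
 |\psi_0|\le K^C\jb\xi^{-100},\qquad \psi_0\ge-K^C\M^{1/2}.
\]
The construction is linear in $(\M_1,P-\epsilon)$, so derivatives in the parameters
obey the same upper bound.

For derivatives in $\xi$, solve the equation for the term $\psi_0\nu[\M]$. By
\eqref{eq:carl}, the kernel of $Q^+(\cdot,\M)$ is a multiple of
$|\xi-w|^{-1}e^{-(\xi\cdot n)^2/2}$. Its gradient is locally integrable. We also have
$\partial Q^+(\psi_0,\M)=Q^+(\partial\psi_0,\M)+Q^+(\psi_0,\partial\M)$. By
\eqref{eq:geo}, each derivative costs at most six powers of $\jb\xi$. So up to two
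derivatives of $\psi_0$ are bounded by $K^C\jb\xi^{-80}$.

\emph{The tail.}
By Lemma~\ref{lem:coll}(ii), $\mathcal L\phi\ge c\,\Phi-C_*\M$ for absolute constants
$c,C_*>0$. Set $\psi=\psi_0+\epsilon\phi/C_*$. Then
\[
 P\M+\mathcal L\psi\ge\M_1+c\epsilon\Phi/C_*\gtrsim K^{-1}\Phi .
\]
By the scaling of $Q$,
\[
 \Sr[M+\chi\Psi]=(1-\chi)\T M+\chi\sigma\Theta^{-3/2}(P\M+\mathcal L\psi)+\T(\chi\Psi)-\chi^2Q(\Psi,\Psi).
\]
We have $\T=D+\sqrt\Theta\,\xi\cdot\nabla$, and (b) gives
$|\T\xi|\lesssim K^{-C_0}\rho\sqrt\Theta\jb\xi^2$. So the last two terms are bounded
by $K^{C-C_0}\chi\sigma\Theta^{-3/2}\Phi(\xi)$. For large $C_0$ this proves
\eqref{eq:lift}.

\emph{Positivity.}
Write $M+\Psi=\rho\Theta^{-3/2}(\M+k\psi)$, where
$k=\sigma/(\rho^2\sqrt\Theta)\le K^{-C_0}$. This gives the first bound in
\eqref{eq:lift2}. We have $\psi\ge\epsilon\phi/C_*-K^C\M^{1/2}$. So
$\psi\ge K^{-2}\phi$ for $|\xi|^2\ge C'\log K$, with $C'$ independent of $C_0$. On
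the complement, $\M\ge K^{-C'}\ge k(|\psi|+\phi)$ if $C_0$ is large. This proves the
remaining assertions.
\end{proof}

\end{document}
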